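\documentclass[reqno, 11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\Pl}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\les}{\lesssim}
\newcommand{\dd}{\,d}
\DeclareMathOperator{\Fav}{Fav}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator*{\slim}{s-lim}
\DeclareMathOperator*{\essinf}{ess\,inf}

\title[Wave Operators and Favard Length]{Structure of Wave Operators under the Optimal Size Condition on the Potential}
\author{Claude}
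\date{Autonomous unpublished manuscript}
\subjclass[2020]{35P25, 47A40, 35J10, 42B35, 44A12}

\begin{document}

\begin{abstract}
We prove that the wave operators of $-\Delta+V$ in $\R^3$ are integrable combinations of isometries and half-space cutoffs, hence bounded on $L^p$ for $1\le p\le\infty$, whenever zero energy is regular and $V$ lies in the space $\F$ with norm
$$
\|V\|_\F=\inf\Big\{\sum_k \Fav(O_k)^{1/2}\|V_k\|_{L^2}\ \Big|\ V=\sum_kV_k,\ V_k=0\text{ outside }O_k\Big\}.
$$
Here $\Fav$ is Favard length. The space $\F$ is invariant under scaling and translations, and no smallness is assumed.

No weaker condition on $|V|$ suffices: every $w\ge0$ outside $\F$ dominates a small real potential whose wave operators are unbounded on $L^1$ and on $L^\infty$.

For $V\in L^{3/2,1}$ we prove boundedness on $L^p$ when $6/5<p<6$, and we show that it can fail for all $p<6/5$ and $p>6$.
\end{abstract}

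\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main result}
Let $H_0=-\Delta$ and $H=H_0+V$ on $\R^3$, where $V$ is a real function in the Lorentz space $L^{3/2,1}$. We study the wave operators
$$
W_\pm=\slim_{t\to\pm\infty}e^{itH}e^{-itH_0}.
$$
Zero energy is called \emph{regular} if $f=-(-\Delta)^{-1}Vf$ has no nonzero bounded solution. This holds when zero is neither an eigenvalue nor a resonance of $H$, see \cite[Lemma 2.1]{bec}.

Our condition on $V$ is expressed through planes. We identify $\Pi=(\omega,t)\in\Pl:=S^2\times\R$ with the oriented plane $\{x\cdot\omega=t\}$ and set $d\Pi=d\omega\dd t$. Let $\chi_\Pi$ be the characteristic function of $\{x\cdot\omega>t\}$, and let $\sigma_\Pi x=x-2(x\cdot\omega-t)\omega$ be the reflection in $\Pi$. The \emph{Favard length} of an open set $O$ is the measure of the set of planes that meet it:
$$
\Fav(O)=\int_{S^2}\big|\{x\cdot\omega\mid x\in O\}\big|\dd\omega .
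$$

\begin{definition}
$\F$ is the space of measurable functions for which
\begin{equation}\label{defF}
\|V\|_\F=\inf\sum_{k=1}^\infty\Fav(O_k)^{1/2}\|V_k\|_{L^2}<\infty .
\end{equation}
The infimum is over all a.e.\ convergent decompositions $V=\sum V_k$ in which $V_k\in L^2$ vanishes outside an open set $O_k$ of finite Favard length.
\end{definition}

This norm is unchanged by isometries and by the scaling $V\mapsto\alpha^2V(\alpha\,\cdot)$. A ball of radius $r$ has Favard length $8\pi r$, so $\F$ contains the space
$$
B=\Big\{V\ \Big|\ \sum_{k\in\Z}2^{k/2}\|V\|_{L^2(2^k\le|x|\le2^{k+1})}<\infty\Big\}
$$
of \cite{bec}. The inclusion is strict: the function $\sum_{j\ge1} j^{-2}\one_{B(x_j,1)}$ is in $\F$ for any centers $x_j$, but is not in $B$ if $|x_j|=2^j$. We will see that $\F\subset L^{3/2,1}$.

Let $G$ be the group of affine isometries of $\R^3$.

\begin{theorem}\label{thm_main}
Let $V\in\F$ be real, with zero energy regular, and let $W$ be one of $W_\pm$, $W_\pm^*$. There are a finite positive measure $\nu$ on $G$ and a function $\ell\in L^1(\Pl\times G,d\Pi\dd\nu)$ such that, for $f\in L^2$,
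\begin{equation}\label{structure}
(Wf)(x)=f(x)+\int_G\int_\Pl \ell(\Pi,\gamma)\,\chi_\Pi(x)\,f(\gamma\sigma_\Pi x)\dd\Pi\dd\nu(\gamma).
\end{equation}
In particular, $W_\pm$ and $W_\pm^*$ are bounded on $L^p$ for $1\le p\le\infty$.
\end{theorem}

\begin{theorem}\label{thm_converse}
Let $w:\R^3\to[0,\infty)$ be measurable, $w\notin\F$, and let $\epsilon>0$. There is a real $V$ with $|V|\le w$ and $\|V\|_{L^{3/2,1}}\le\epsilon$ such that zero energy is regular and each of $W_\pm$, $W_\pm^*$ is unbounded on $L^1$ and on $L^\infty$.
\end{theorem}

\noindent{\bfseries Interpretation.} Fix a majorant $w$ and consider all real $V\in L^{3/2,1}$ with $|V|\le w$ and zero energy regular. By the two theorems, the following are equivalent: (\ref{structure}) holds for all these $V$; their wave operators are all bounded on $L^1$; they are all bounded on $L^\infty$; $w\in\F$.

Formula (\ref{structure}) is a special case of the one stated in \cite[Theorem 1.1]{bec}, which has the form $Wf=f+\iint f(sx+y)\dd g_{s,y}(x)\dd y$ with $s\in \mathrm O(3)$. Indeed, the translation part of $\gamma\sigma_\Pi$ is $y=\gamma(2t\omega)$, and its distribution is absolutely continuous for each $\gamma$.

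\subsection{Overview and history of the problem}
The identity $m(H)P_c=W_\pm m(H_0)W_\pm^*$, in which $P_c$ projects on the continuous spectrum, turns $L^p$ bounds for $W_\pm$ into estimates for functions of $H$. In $\R^3$, with zero energy regular, the earlier results are as follows.

\begin{enumerate}
\item Yajima \cite{yaj} proved $L^p$ boundedness, $1\le p\le\infty$, if $|V|\les\langle x\rangle^{-5-\epsilon}$ or if $\langle x\rangle^{1+\epsilon}V$ is small in $L^2$.
\item Beceanu \cite{bec} introduced the structure formula and stated it for all $V\in B$.
\item Beceanu--Schlag \cite{bs1} pointed out that \cite{bec} contains inaccuracies. They proved a corrected formula under the stronger assumption $\langle x\rangle^{1+\epsilon}V\in L^2$, which corresponds to the decay $\langle x\rangle^{-5/2-\epsilon}$.
\item In \cite{bs2} they treated potentials that are small in a scaling-invariant norm built from restrictions to planes. A scaling-invariant theory for large potentials was left open there and in the survey \cite{schlag}.
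\end{enumerate}

Theorem \ref{thm_main} provides such a theory. It includes the statement of \cite{bec} and covers, for example, $|V|\les\langle x\rangle^{-2-\epsilon}$.

Negative results are known for singular zero energy \cite{yaj2,cmy}, for rough potentials in dimensions above three \cite{egg}, and for slowly decaying potentials on the line \cite{ht}. We know of no earlier counterexample in $\R^3$ with $V\in L^{3/2,1}$ and zero energy regular. For dispersive estimates, by contrast, $V\in L^{3/2,1}$ is enough \cite{bg}.

The proof of Theorem \ref{thm_main} uses three ideas from this literature. The formula for the first Born term goes back to \cite{yaj}. Iterating it by composing reflections is the idea of \cite{bec}. Summing a divergent Born series by local inversion in frequency, as in Wiener's theorem, comes from \cite{bec,bg,bs1}.

Two points are new. First, the coefficient of the first Born term is essentially a derivative of the Radon transform, so it splits into Hardy space atoms carried by the projections of the support of $V$. This produces Favard length. Second, we freeze the frequency only in an operator acting on a fixed ball, where freezing is harmless. The tail of $V$ is absorbed beforehand by a Neumann series.

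The norm (\ref{defF}) is modeled on Zorko's block spaces \cite{zorko}, in which the $O_k$ are balls. The proof of Theorem \ref{thm_converse} combines a case of Maurey's factorization theorem \cite{maurey}, which we reprove, with random oscillating potentials.

\subsection{Further research directions}
Theorem \ref{thm_converse} concerns conditions on $|V|$ only. It does not exclude results outside $\F$ that exploit regularity or cancellation, and we do not claim that $\F$ contains the class of \cite{bs2}.

For the smaller class in \cite{bs1}, more is known than we prove here: the bounds are quantitative, and $\gamma$ can be taken to be a translation. Finally, we leave open the endpoints $p=6/5$ and $p=6$ in Theorem \ref{thm_lorentz} below.

\subsection{Extensions and applications}
\paragraph{\bfseries Radial majorants.} The space $B$ is exactly the radial part of $\F$.

\begin{corollary}\label{cor_radial}
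A radial function belongs to $\F$ if and only if it belongs to $B$. Hence there are real potentials $V\in L^{3/2,1}$ of each of the following kinds, with zero energy regular and $W_\pm$ unbounded on $L^1$ and on $L^\infty$:
\begin{enumerate}
\item[(i)] $|V(x)|\le\langle x\rangle^{-2}/\log(2+|x|)$;
\item[(ii)] $V$ has compact support and lies in $L^q$ for all $q<2$.
\end{enumerate}
\end{corollary}

\paragraph{\bfseries Potentials in $L^{3/2,1}$.} Although the structure formula fails in this class, a range of $L^p$ bounds survives.

\begin{theorem}\label{thm_lorentz}
{\rm(i)} If $V\in L^{3/2,1}$ is real and zero energy is regular, then $W_\pm$ and $W_\pm^*$ are bounded on $L^p$ for $6/5<p<6$.

{\rm(ii)} There is a real $V$, of arbitrarily small $L^{3/2,1}$ norm, such that $W_\pm$ and $W_\pm^*$ are unbounded on $L^p$ for every $p\in[1,6/5)\cup(6,\infty]$.
\end{theorem}

\section{Proof of the statements}
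\subsection{Notations}
We put $\widehat f(\eta)=\int e^{-ix\cdot\eta}f(x)\dd x$ and
$$
\|U\|_{3/2,1}=\int_0^\infty|\{|U|>s\}|^{2/3}\dd s,\qquad
\|U\|_\K=\sup_x\int\frac{|U(y)|}{|x-y|}\dd y\les\|U\|_{3/2,1}.
$$
Let $R_0(z)=(H_0-z)^{-1}$. For $\lambda\ge0$, $R_\lambda=R_0(\lambda^2+i0)$ has the kernel $e^{i\lambda|x-y|}/(4\pi|x-y|)$. Thus $\|R_\lambda U\|_{L^\infty\to L^\infty}\les\|U\|_\K$.

A \emph{symbol} is a bounded Borel function $\phi(x,\eta)$ on $\R^3\times\R^3$. For Schwartz $f$ let
$$
(\Op\phi)f(x)=(2\pi)^{-3}\int\phi(x,\eta)\widehat f(\eta)\dd\eta .
$$
We write $e(x,\eta)=e_\eta(x)=e^{i\eta\cdot x}$. A family of operators in $x$, indexed by $\eta$, acts on symbols separately for each $\eta$. The main example is
$$
(A_U\phi)(\cdot,\eta)=R_{|\eta|}\big(U\phi(\cdot,\eta)\big).
$$
Also:
\begin{itemize}
\item[$\ast$] $K$ denotes a ball centered at $0$, and $\B(Z)$ the bounded operators on $Z$;
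\item[$\ast$] $\A$ is the algebra of Fourier transforms $m(\eta)$ of finite measures, normed by total variation, so that $\|m\|_\A\les\|m\|_{H^2}$;
\item[$\ast$] for $T\in\B(L^2)$, $\|T\|_{p\to p}$ is the supremum of $|\langle Tf,g\rangle|$ over $f,g\in L^2$ with $\|f\|_p,\|g\|_{p'}\le1$.
\end{itemize}

\subsection{Preliminary lemmas}
We take the following spectral facts from \cite[Sections 3 and 4]{bs1}. At positive energies they rest on \cite{gs,ij}.

\begin{lemma}\label{lem_spec}
Let $V\in L^{3/2,1}$ be real, with zero energy regular. Then $I+R_\lambda V$ is invertible on $L^\infty$ for every $\lambda\ge0$, with uniformly bounded inverses. The operators $W_\pm$ exist and are isometries on $L^2$.
\end{lemma}

For such $V$, let $\psi$ be the unique symbol that satisfies
\begin{equation}\label{LS}
\psi+A_V\psi=e .
\end{equation}

\begin{lemma}\label{lem_stat}
$W_-=\Op\psi$ and $W_+f=\overline{W_-\overline f}$.
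\end{lemma}
\begin{proof}
The second identity holds because $H$ and $H_0$ commute with complex conjugation. For the first, let $\widehat f\in C_c^\infty$ and $z=|\eta|^2+i\epsilon$. Since $Ve_\eta\in L^{3/2}\subset H^{-1}$, an integration by parts in $t$ gives
$$
\epsilon\int_{-\infty}^0e^{\epsilon t}e^{itH}e^{-itH_0}f\dd t=f-(2\pi)^{-3}\int(H-z)^{-1}(Ve_\eta)\,\widehat f(\eta)\dd\eta .
$$
The left side tends to $W_-f$ as $\epsilon\downarrow0$.

Meanwhile $R_0(z)V\to R_{|\eta|}V$ in $\B(L^\infty)$, locally uniformly in $\eta$. So for small $\epsilon$ we may set $u=(I+R_0(z)V)^{-1}e_\eta$, and $u\to\psi(\cdot,\eta)$. The function $e_\eta-u=R_0(z)Vu$ lies in $H^1$ and solves $(H-z)(e_\eta-u)=Ve_\eta$. Hence the right side above tends to $(\Op\psi)f$.
\end{proof}

\begin{lemma}\label{lem_lap}
The map $\lambda\mapsto\one_KR_\lambda\one_K\in\B(L^2(K))$ extends to an entire function. For $\lambda\ge0$ and $k\ge0$,
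$$
\|\partial_\lambda^k\one_KR_\lambda\one_K\|_{2\to2}\le C_{K,k}\langle\lambda\rangle^{-1}.
$$
\end{lemma}
\begin{proof}
The first claim is clear from the kernel. Let $\rho\in C_c^\infty(\R)$ equal $1$ on $[0,\operatorname{diam}K]$. The $k$-th derivative is the compression to $K$ of the Fourier multiplier
$$
i^k\int_0^\infty e^{i\lambda r}\,r^k\rho(r)\frac{\sin(r|\xi|)}{|\xi|}\dd r .
$$
The amplitude vanishes at $r=0$, and it and its $r$-derivative are bounded uniformly in $\xi$. Integrate by parts once.
\end{proof}

\subsection{Spaces of functions}
\begin{lemma}\label{lem_F}
$\F$ is a Banach space, continuously embedded in $L^{3/2,1}$, in which $C_c^\infty$ is dense. If $|U|\le|V|$ then $\|U\|_\F\le\|V\|_\F$. If $V\in\F$, $|g_n|\le1$, and $g_n\to0$ a.e., then $\|g_nV\|_\F\to0$.
\end{lemma}
\begin{proof}
The volume of $O$ is at most the product of the lengths of its projections on three orthogonal axes. Apply the arithmetic-geometric mean inequality and average over frames to get $|O|^{1/3}\les\Fav(O)$. So, if $U$ vanishes outside $O$,
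$$
\|U\|_{3/2,1}\les|O|^{1/6}\|U\|_2\les\Fav(O)^{1/2}\|U\|_2 .
$$
This gives the embedding. Absolutely convergent series converge in $\F$, as one sees by concatenating decompositions. The other claims follow by treating each term of (\ref{defF}) in $L^2(O_k)$.
\end{proof}

We need a second description of the norm. For measurable $w\ge0$ and Borel $q\ge0$ on $\R^3\times S^2$, set
$$
h_q(\Pi)=\int_\Pi w(x)^2q(x,\omega)\dd S(x),\qquad N(w,q)=\int_\Pl h_q^{1/2}\dd\Pi .
$$
Call $q$ a \emph{density} if $\int_{S^2}q(x,\omega)\dd\omega=1$ for all $x$. Let $N(w)$ be the supremum of $N(w,q)$ over all densities. Then $N$ is monotone and countably subadditive, and $N(w_n)\uparrow N(w)$ whenever $w_n\uparrow w$.

\begin{lemma}\label{lem_N}
A function $w\ge0$ lies in $\F$ if and only if $N(w)<\infty$, and $N(w)\le\|w\|_\F\les N(w)$.
\end{lemma}
\begin{proof}
For a density $q$ we have $\int h_q\dd\Pi=\|w\|_2^2$. If $w$ vanishes outside $O$, Cauchy--Schwarz gives $N(w)\le\Fav(O)^{1/2}\|w\|_2$. Subadditivity then yields $N(w)\le\|w\|_\F$.

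Conversely, let $N=N(w)<\infty$. Take densities $q_n$ with $N(w,q_n)\to N$ and put $a_n=h_{q_n}^{1/2}$. The average of two densities is a density, and
$$
\Big(\frac{a^2+b^2}2\Big)^{1/2}-\frac{a+b}2\ge\frac{(a-b)^2}{5(a+b)}\qquad(a,b\ge0).
$$
Hence $\|a_n-a_m\|_1^2\le2N\int(a_n-a_m)^2/(a_n+a_m)\to0$. So $a_n$ converges in $L^1(\Pl)$ to a finite Borel function $\Phi\ge0$ with $\int\Phi=N$.

Let $q$ be any density and $\delta>0$. Applying Fatou's lemma to the densities $(q_n+\delta q)/(1+\delta)$, we get $\int(\Phi^2+\delta h_q)^{1/2}\le(1+\delta)^{1/2}N$. Subtract $\int\Phi$, divide by $\delta$, and let $\delta\downarrow0$. By monotone convergence,
$$
\iint\frac{w(x)^2q(x,\omega)}{\Phi(\omega,x\cdot\omega)}\dd\omega\dd x=\int\frac{h_q}{\Phi}\dd\Pi\le N,
$$
with the convention $0/0=0$. Put $\Phi_*(x)=\essinf_\omega\Phi(\omega,x\cdot\omega)$. Choose $q(x,\cdot)$ uniform on $\{\omega\mid\Phi(\omega,x\cdot\omega)<\Phi_*(x)+\epsilon\}$ and let $\epsilon\downarrow0$. We obtain $\int w^2/\Phi_*\le N$. In particular $w=0$ a.e.\ on $\{\Phi_*=0\}$.

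For $k\in\Z$ let
$$
E_k=\{2^k<\Phi_*\le2^{k+1}\},\qquad F_{k,\omega}=\{t\mid\Phi(\omega,t)>2^k\}.
$$
Let $O_k$ be the union of the open balls more than half of whose volume lies in $E_k$. It contains almost every point of $E_k$.

For a.e.\ $\omega$, almost every $x\in E_k$ satisfies $x\cdot\omega\in F_{k,\omega}$. So if one of these balls has radius $r$ and projects on the interval $I$, then $\frac23\pi r^3\le\pi r^2|I\cap F_{k,\omega}|$. This says that $|I\cap F_{k,\omega}|\ge|I|/3$. By the Hardy--Littlewood weak type inequality, the projection of $O_k$ has length $\les|F_{k,\omega}|$. Hence $\Fav(O_k)\les|\{\Phi>2^k\}|$, and
$$
\|w\|_\F\les\Big(\sum_k2^k|\{\Phi>2^k\}|\Big)^{1/2}\Big(\sum_k2^{-k}\int_{E_k}w^2\Big)^{1/2}\les N. \qedhere
$$
\end{proof}

Next we define the space in which (\ref{LS}) will be solved. Adjoin to $\Pl$ an isolated point $\infty$, with $\chi_\infty=1$.

\begin{definition}
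$X$ is the space of symbols
\begin{equation}\label{defX}
\phi(x,\eta)=\int\chi_\Pi(x)\,e^{i\eta\cdot\gamma x}\dd\mu(\Pi,\gamma),
\end{equation}
where $\mu$ is a finite complex measure on $(\Pl\cup\{\infty\})\times G$. The norm $\|\phi\|_X$ is the infimum of the total variations of such $\mu$.
\end{definition}

As a quotient of a space of measures by a closed subspace, $X$ is a Banach space. Since $(\Op\phi)f(x)=\int\chi_\Pi(x)f(\gamma x)\dd\mu$, we have
\begin{equation}\label{OpX}
\sup|\phi|\le\|\phi\|_X,\qquad\|\Op\phi\|_{p\to p}\le\|\phi\|_X\quad(1\le p\le\infty).
\end{equation}

\subsection{The structure of the Born terms}
Define
$$
LU(\omega,t)=\frac i{(2\pi)^3}\int_0^\infty\widehat U(r\omega)e^{irt}\,r\dd r .
$$
By the Hausdorff--Young inequality, $L$ is continuous from $L^{3/2}$ to distributions on $\Pl$. For real $U$,
\begin{equation}\label{symm}
LU(-\omega,-t)=-\overline{LU(\omega,t)}.
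\end{equation}

\begin{lemma}\label{lem_L}
If $U\in\F$, then $\|LU\|_{L^1(\Pl)}\les\|U\|_\F$. For all $x,\eta\in\R^3$ and $\gamma\in G$,
\begin{equation}\label{born}
R_{|\eta|}\big(Ue^{i\eta\cdot\gamma(\cdot)}\big)(x)=\int_\Pl LU(\Pi)\,\chi_\Pi(x)\,e^{i\eta\cdot\gamma\sigma_\Pi x}\dd\Pi .
\end{equation}
\end{lemma}
\begin{proof}
Let $U\in C_c^\infty(O)$ and $u(\omega,t)=\partial_t\int_{\Pi}U\dd S$. Then $LU=(2\pi)^{-2}P_+u$, where $P_+$ projects on positive frequencies in $t$. Also $\|u\|_{L^2(\Pl)}=C\|U\|_2$ by Plancherel's theorem.

Fix $\omega$. The projection $O_\omega=\{x\cdot\omega\mid x\in O\}$ is a disjoint union of open intervals $I$. The function $t\mapsto\int_\Pi U\dd S$ has compact support in $O_\omega$, so $u(\omega,\cdot)$ has integral zero over each $I$. The standard estimate for Hardy space atoms gives $\|P_+(\one_Iu)\|_{L^1_t}\les|I|^{1/2}\|u\|_{L^2(I)}$. Summing over $I$,
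$$
\|LU(\omega,\cdot)\|_{L^1_t}\les|O_\omega|^{1/2}\|u(\omega,\cdot)\|_{L^2_t}.
$$
Integration in $\omega$ yields $\|LU\|_1\les\Fav(O)^{1/2}\|U\|_2$. This extends to $U\in L^2(O)$ by density, and the first claim follows by summation.

By continuity, it is enough to prove (\ref{born}) for $U\in C_c^\infty$. Write $\gamma x=sx+y$ with $s\in\mathrm O(3)$. Since $|s^T\eta|=|\eta|$, replacing $\eta$ by $s^T\eta$ reduces matters to $\gamma=I$. In polar coordinates $\xi=r\omega$,
$$
\frac1{|\xi+\eta|^2-|\eta|^2-i\epsilon}=\frac ir\int_0^\infty e^{-i\tau(r+2\omega\cdot\eta)-\epsilon\tau/r}\dd\tau .
$$
Therefore $R_0(|\eta|^2+i\epsilon)(Ue_\eta)(x)$ equals
$$
\frac i{(2\pi)^3}\int_{S^2}\int_0^\infty e^{i\eta\cdot(x-2\tau\omega)}\int_0^\infty\widehat U(r\omega)e^{ir(x\cdot\omega-\tau)}\,re^{-\epsilon\tau/r}\dd r\dd\tau\dd\omega .
$$
For every $a>0$, the first derivative of $re^{-a/r}$ increases from $0$ to $1$. Two integrations by parts in $r$ thus bound the inner integral by $C_x\langle\tau\rangle^{-2}$, uniformly in $\epsilon$ and $\omega$. Let $\epsilon\downarrow0$ and substitute $t=x\cdot\omega-\tau$, noting that $x-2\tau\omega=\sigma_\Pi x$.
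\end{proof}

Integrating (\ref{born}) gives the following. Let $\mu$ be a measure on a parameter space, let $\alpha\mapsto\gamma_\alpha\in G$ be measurable, and let $\alpha\mapsto U_\alpha\in\F$ be Bochner integrable. Then
\begin{equation}\label{avg}
\Big\|\int R_{|\eta|}\big(U_\alpha e^{i\eta\cdot\gamma_\alpha(\cdot)}\big)\dd\mu(\alpha)\Big\|_X\les\int\|U_\alpha\|_\F\dd|\mu|(\alpha).
\end{equation}
For $U\in\F$, the map $\Pi\mapsto\chi_\Pi U\in\F$ is continuous by Lemma \ref{lem_F}. So (\ref{defX}) and (\ref{avg}) imply
\begin{equation}\label{AX}
\|A_U\|_{\B(X)}\les\|U\|_\F .
\end{equation}

Let $W_1(U)=-\Op(A_Ue)$ be the first Born term. In (\ref{born}) with $\gamma=I$, substitute $y=\sigma_\Pi x$, so that $d\Pi=dy/(2|x-y|^2)$. This shows that $W_1(U)$ has the kernel
\begin{equation}\label{kernel}
k_U(x,y)=-\frac{LU\big(\omega,\frac12\omega\cdot(x+y)\big)}{2|x-y|^2},\qquad\omega=\frac{x-y}{|x-y|}.
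\end{equation}
For real $U$, (\ref{symm}) gives $k_U(y,x)=-\overline{k_U(x,y)}$, that is, $W_1(U)^*=-W_1(U)$.

\subsection{A theorem of Wiener type}
We state the inversion argument abstractly, because it is used in two different spaces. For a $C^4$ function $M:\R^3\to\B(L^2(K))$, put
$$
[M]=\sum_{|\alpha|\le4}\int\|\partial^\alpha M(\eta)\|\dd\eta,\qquad\Gamma[M]=R_{|\eta|}M(\eta)\one_K .
$$
If $[M]<\infty$, then Fourier inversion gives
\begin{equation}\label{inv}
M(\eta)=\int e^{i\eta\cdot y}M_y\dd y,\qquad\|M_y\|\les[M]\langle y\rangle^{-4}.
\end{equation}

\begin{definition}
A Banach space $Z$ of symbols is \emph{admissible} if $e\in Z$, $\sup|\phi|\les\|\phi\|_Z$, and
\begin{enumerate}
\item[(a)] $\|m\phi\|_Z\le\|m\|_\A\|\phi\|_Z$ for $m=m(\eta)\in\A$;
\item[(b)] $\|\Gamma[M]\|_{\B(Z)}\le C_K[M]$ for every ball $K$ and every $M$ as above.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem_Xadm}
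$X$ is admissible.
\end{lemma}
\begin{proof}
Property (a) follows by composing $\gamma$ with translations. For (b), let $\gamma x=sx+y_0$ and consider the $L^2(K)$-valued function
$$
\eta\mapsto e^{-i\eta\cdot sx}M(\eta)\big(\one_K\chi_\Pi e^{i\eta\cdot s(\cdot)}\big).
$$
Since $K$ is bounded, its derivatives of order at most four have $L^1$ norm at most $C_K[M]$. By Fourier inversion,
$$
M(\eta)\big(\one_K\chi_\Pi e^{i\eta\cdot\gamma(\cdot)}\big)(x)=\int U_{\Pi,s,y}(x)\,e^{i\eta\cdot(\gamma x+y)}\dd y .
$$
Here $U_{\Pi,s,y}\in L^2(K)$ is continuous in its parameters and has norm at most $C_K[M]\langle y\rangle^{-4}$. Since $L^2(K)\subset\F$, we may integrate against $\mu$ and apply (\ref{avg}).
\end{proof}

\begin{proposition}\label{prop_wiener}
Let $Z$ be admissible and let $V\in L^{3/2,1}$ be real, with zero energy regular. Suppose there are bounded, compactly supported $V^{(n)}$ such that $V^{(n)}\to V$ in $L^{3/2,1}$ and $A_{V^{(n)}}\to A_V$ in $\B(Z)$. Then $\psi\in Z$.
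\end{proposition}
\begin{proof}
We find an element of $Z$ that agrees with $\psi$ for large $|\eta|$ and, for each $\eta_0$, one that agrees with $\psi$ for $\eta$ near $\eta_0$. A finite smooth partition of unity in $\eta$ and (a) then complete the proof. Fix $\zeta\in C_c^\infty(\R^3)$ with $\zeta=1$ for $|\eta|\le1$ and $\zeta=0$ for $|\eta|\ge2$.

\emph{High frequencies.} The $\A$ norm of $m_\Lambda=1-\zeta(\eta/\Lambda)$ is bounded uniformly in $\Lambda$. Choose $U=V^{(n)}$ so that $\|m_\Lambda(A_V^5-A_U^5)\|_{\B(Z)}\le1/4$ for all $\Lambda$. On a ball containing the support of $U$,
$$
m_\Lambda A_U^5=\Gamma[M],\qquad M=m_\Lambda U(R_{|\eta|}U)^4 .
$$
For $\Lambda\ge1$, Lemma \ref{lem_lap} gives $[M]\les\int_{|\eta|\ge\Lambda}|\eta|^{-4}\dd\eta\les\Lambda^{-1}$. So $\|m_\Lambda A_V^5\|_{\B(Z)}\le1/2$ for large $\Lambda$. The symbol
$$
(I-A_V+A_V^2-A_V^3+A_V^4)(I+m_\Lambda A_V^5)^{-1}e\in Z
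$$
solves (\ref{LS}) for $|\eta|\ge2\Lambda$. By Lemma \ref{lem_spec} it equals $\psi$ there.

\emph{Reduction to a ball.} Write $V=V_1+V_2$, with $V_1=V^{(n)}$ and $n$ so large that $A_{V_2}$ has norm less than $1/2$ on $Z$ and all the $R_\lambda V_2$ have norm less than $1/2$ on $L^\infty$. Then $J=(I+A_{V_2})^{-1}\in\B(Z)$. At frequency $\eta$ it acts as $J_{|\eta|}$, where $J_\lambda=(I+R_\lambda V_2)^{-1}$. Equation (\ref{LS}) is equivalent to
\begin{equation}\label{LS2}
(I+JA_{V_1})\psi=Je .
\end{equation}

Let $K$ contain the support of $V_1$, and define $T_\lambda=\one_KJ_\lambda R_\lambda V_1$ on $L^2(K)$. This operator is compact, because $R_\lambda:L^2(K)\to L^\infty$ is compact. Suppose $u=-T_\lambda u$. Then the bounded function $v=-J_\lambda R_\lambda V_1u$ equals $u$ on $K$, so it solves $(I+R_\lambda V)v=0$. Hence $v=0$ and $u=0$. Thus $I+T_\lambda$ is invertible for every $\lambda\ge0$.

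\emph{Bounded frequencies.} Fix $\eta_0$ and put
$$
\lambda_0=|\eta_0|,\qquad Q=(I+T_{\lambda_0})^{-1},\qquad\zeta_\delta=\zeta\big((\eta-\eta_0)/\delta\big).
$$
The norm $\|\zeta_\delta\|_\A$ does not depend on $\delta$. For $\delta\le1/2$ set
$$
\Xi=I-J\,\Gamma[\zeta_1V_1Q]\in\B(Z),\qquad
\mathcal E=\zeta_\delta\,JR_{|\eta|}V_1(T_{\lambda_0}-T_{|\eta|})Q\one_K .
$$
Since $I-(I+T_\lambda)Q=(T_{\lambda_0}-T_\lambda)Q$, we have
$$
(I+JA_{V_1})\Xi=I+\mathcal E\qquad\text{for }|\eta-\eta_0|\le\delta .
$$
It suffices to show that $\|\mathcal E\|_{\B(Z)}<1$ for small $\delta$. For then $\Xi(I+\mathcal E)^{-1}Je\in Z$ solves (\ref{LS2}), and so equals $\psi$, for $|\eta-\eta_0|\le\delta$.

Let $V_3=V^{(j)}-V_1$ and $J'=\sum_{k\le j}(-A_{V_3})^k$, and let $J'_\lambda$ be the corresponding operators on $L^\infty$. As $j\to\infty$, $J'\to J$ in $\B(Z)$ and $J'_{\lambda_0}\to J_{\lambda_0}$ in $\B(L^\infty)$. Since $V_1$ and $V_3$ are bounded with compact support, $P_\lambda=\one_KJ'_\lambda R_\lambda V_1$ is an entire $\B(L^2(K))$-valued function of $\lambda$. Thus
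$$
P_{\lambda_0}-P_\lambda=(\lambda-\lambda_0)\big(P^0(\lambda^2)+\lambda P^1(\lambda^2)\big)
$$
with $P^0$, $P^1$ entire. Splitting $T_{\lambda_0}-T_\lambda$ as $(T_{\lambda_0}-P_{\lambda_0})+(P_\lambda-T_\lambda)+(P_{\lambda_0}-P_\lambda)$, we obtain
\begin{align*}
\mathcal E={}&\zeta_\delta J\,\Gamma[\zeta_1V_1(T_{\lambda_0}-P_{\lambda_0})Q]+\zeta_\delta JA_{V_1}(J'-J)\,\Gamma[\zeta_1V_1Q]\\
&+\zeta_\delta\,(|\eta|-\lambda_0)\,J\Big(\Gamma[\zeta_1V_1P^0(|\eta|^2)Q]+|\eta|\zeta_1\,\Gamma[\zeta_1V_1P^1(|\eta|^2)Q]\Big).
\end{align*}
By (a) and (b), the first two terms have norm less than $1/4$ each, for all $\delta\le1/2$, once $j$ is large. Fix such a $j$.

In the third term, $|\eta|\zeta_1\in H^2\subset\A$. Moreover, by rescaling,
$$
\|\zeta_\delta\,(|\eta|-\lambda_0)\|_\A\les\big\|\zeta(\xi)\big(|\eta_0+\delta\xi|-|\eta_0|\big)\big\|_{H^2_\xi}=O(\delta),
$$
both when $\eta_0=0$ and when $\eta_0\ne0$. So the third term tends to zero with $\delta$.
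\end{proof}

\subsection{Proofs of the main statements}
\begin{proof}[Proof of Theorem \ref{thm_main}]
By Lemmas \ref{lem_F} and \ref{lem_Xadm} and by (\ref{AX}), Proposition \ref{prop_wiener} applies with $Z=X$. So $\psi$ has the form (\ref{defX}) for some $\mu$. Inserting this into $\psi=e-A_V\psi$ and using (\ref{born}),
$$
\psi(x,\eta)=e^{i\eta\cdot x}-\iint L(\chi_{\Pi'}V)(\Pi)\,\chi_\Pi(x)\,e^{i\eta\cdot\gamma\sigma_\Pi x}\dd\Pi\dd\mu(\Pi',\gamma).
$$
Let $\nu$ be the marginal of $|\mu|$ on $G$. The image of the finite measure $-L(\chi_{\Pi'}V)(\Pi)\dd\Pi\dd\mu$ in the variables $(\Pi,\gamma)$ is absolutely continuous with respect to $d\Pi\dd\nu$. Call its Radon--Nikodym derivative $\ell$. Lemma \ref{lem_stat} now gives (\ref{structure}) for $W_-$ and Schwartz $f$. By Minkowski's inequality the right side is bounded on every $L^p$, so the formula extends to $f\in L^2$. Conjugation gives it for $W_+$.

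Finally, the adjoint of $f\mapsto\chi_\Pi\,f(\gamma\sigma_\Pi\,\cdot)$ is $f\mapsto\chi_{\widetilde\Pi}\,f(\gamma^{-1}\sigma_{\widetilde\Pi}\,\cdot)$, where $\widetilde\Pi$ is $\gamma\Pi$ with the opposite orientation. The map $\Pi\mapsto\widetilde\Pi$ preserves $d\Pi$. Hence $W_\pm^*$ also have the form (\ref{structure}).
\end{proof}

We turn to the converse. Fix $\epsilon_0>0$ such that $\|V\|_{3/2,1}\le\epsilon_0$ implies $\|R_\lambda V\|_{L^\infty\to L^\infty}\le1/2$. For such $V$, zero energy is regular and $|\psi|\le2$. We write $W(V)$ for $W_-$.

\begin{lemma}\label{lem_cont}
Let $V$ and $V_j=V+U_j$ be real, with $L^{3/2,1}$ norms at most $\epsilon_0$. Assume one of the following:
\begin{enumerate}
\item[(i)] $U_j\to0$ in $L^{3/2,1}$;
\item[(ii)] the $U_j$ are uniformly bounded, are supported in a fixed ball, and tend to $0$ weakly in $L^2$;
\item[(iii)] $U_j=U(\cdot+y_j)$, with $U\in L^{3/2,1}$ and $|y_j|\to\infty$.
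\end{enumerate}
Then the corresponding symbols satisfy $\psi_j\to\psi$ pointwise, and
$$
\|W(V)\|_{p\to p}\le\liminf_j\|W(V_j)\|_{p\to p}\qquad(1\le p\le\infty).
$$
\end{lemma}
\begin{proof}
We have $\psi_j-\psi=-\sum_{n\ge0}(-A_{V_j})^nA_{U_j}\psi$, and the $n$-th term is $O(2^{-n})$. In each case $A_{U_j}\psi\to0$ pointwise; in case (iii) this is because $|U|*|x|^{-1}$ vanishes at infinity. By the same fact and dominated convergence, $A_{V_j}\phi_j\to0$ pointwise whenever the $\phi_j$ are uniformly bounded and tend to $0$ pointwise. So every term tends to $0$, and $\psi_j\to\psi$.

By Lemma \ref{lem_stat}, the isometries $W(V_j)$ then converge weakly to $W(V)$. This implies the last claim.
\end{proof}

\begin{lemma}\label{lem_random}
Let $w\ge0$ be bounded and supported in $B(0,\varrho)$. There are real $U_j$, with $|U_j|\le w$ and $U_j\to0$ weakly in $L^2$, such that
$$
\liminf_j\int_{|t|\le\varrho}|LU_j|\dd\Pi\ge cN(w),
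$$
where $c>0$ is an absolute constant.
\end{lemma}
\begin{proof}
Choose a density $q$ with $N(w,q)\ge N(w)/2$. Fix a nonzero radial $b\in C_c^\infty(B(0,1))$ with $0\le b\le1$. For $\theta\in S^2$ and $\beta>0$ put $b_\theta(x)=b(x)\sin(\beta\theta\cdot x)$ and
$$
\kappa(\theta,\omega)=\int_\R|Lb_\theta(\omega,t)|^2\dd t=(2\pi)^{-5}\int_0^\infty|\widehat{b_\theta}(r\omega)|^2r^2\dd r .
$$
This function depends only on $\theta\cdot\omega$. As $\beta\to\infty$, the measure $\kappa(\theta,\omega)\dd\omega$ tends to $c_0(\delta_\theta+\delta_{-\theta})$, where $c_0=\|b\|_2^2/(16\pi^2)$. Hence
$$
\widetilde q(x,\omega):=\int\kappa(\theta,\omega)q(x,\theta)\dd\theta\longrightarrow c_0\big(q(x,\omega)+q(x,-\omega)\big)
$$
in $L^1(B(0,\varrho)\times S^2)$. By Cauchy--Schwarz, $N(w,\cdot)$ is continuous on nonnegative functions in this space. So we can fix $\beta$ with $N(w,\widetilde q)\ge c_0^{1/2}N(w)/4$.

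Let $0<\delta<1$. Independently for each $n\in\Z^3$, choose a point $x_n$ uniformly in $\delta(n+[0,1]^3)$, then a direction $\theta_n$ with law $q(x_n,\theta)\dd\theta$, and an independent fair sign $\varepsilon_n$. Set
$$
g=\sum_n\varepsilon_nb_{\theta_n}\Big(\frac{x-x_n}\delta\Big),\qquad
\widetilde U=\sum_n\varepsilon_nw(x_n)\,b_{\theta_n}\Big(\frac{x-x_n}\delta\Big).
$$
Then $|g|\le27$. Since each $b_\theta$ has integral zero, $g\to0$ weakly-$*$ in $L^\infty$ as $\delta\to0$, whatever the random choices. Also
$$
\E\|wg-\widetilde U\|_2^2\le\delta^{-3}\iint_{|x-x'|<\delta}|w(x)-w(x')|^2\dd x\dd x'\longrightarrow0 .
$$
Both functions are supported in $B(0,\varrho+1)$, so $\E\|L(wg-\widetilde U)\|_1\to0$ by Lemma \ref{lem_L}.

At a fixed $\Pi=(\omega,t)$, $S=L\widetilde U(\Pi)$ is the finite sum of the independent symmetric variables
$$
S_n=\varepsilon_nw(x_n)\,\delta\,Lb_{\theta_n}\big(\omega,(t-x_n\cdot\omega)/\delta\big),\qquad|S_n|\le C\delta .
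$$
Its variance is
$$
v(\Pi)^2=\iint w(x)^2q(x,\theta)\,\delta^{-1}\big|Lb_\theta\big(\omega,(t-x\cdot\omega)/\delta\big)\big|^2\dd\theta\dd x .
$$
For fixed $\theta$ and $\omega$, the $x$-integral is a convolution in $t$ with an approximate identity of mass $\kappa(\theta,\omega)$. Therefore $v^2\to h_{\widetilde q}$ in $L^1(\Pl)$, and $\int_{|t|\le\varrho}v\dd\Pi\to N(w,\widetilde q)$.

Now $\E|S|^4\le3v^4+C^2\delta^2v^2$, while H\"older's inequality gives $v^2\le(\E|S|)^{2/3}(\E|S|^4)^{1/3}$. Together these imply $\E|S|\ge v/2-C\delta$. Hence
$$
\liminf_{\delta\to0}\E\int_{|t|\le\varrho}|L(wg)|\dd\Pi\ge\tfrac12N(w,\widetilde q).
$$
For $\delta=1/j$ take $U_j=wg/27$, with a realization of $g$ for which the integral is at least its mean.
\end{proof}

For these potentials the higher Born terms cannot cancel the first one.

\begin{lemma}\label{lem_nonlinear}
Let $V_0$ be real and $w\ge0$, both bounded with compact support, and let $\|V_0\|_{3/2,1}+\|w\|_{3/2,1}\le\epsilon_0$. The functions $U_j$ of Lemma \ref{lem_random} satisfy
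$$
\liminf_j\|W(V_0+U_j)-W(V_0)\|_{p\to p}\ge\tfrac c2N(w)\qquad(p=1,\infty).
$$
\end{lemma}
\begin{proof}
Let $K$ contain $B(0,2\varrho+2)$ and the support of $V_0$. Let $\psi_0$ and $\psi_j$ correspond to $V_0$ and $V_0+U_j$. Iterating (\ref{LS}),
$$
\Theta_j:=\psi_j-\psi_0+A_{U_j}e=A_{V_0+U_j}^2\psi_j-A_{V_0}^2\psi_0 .
$$
By the first expression and Lemma \ref{lem_cont}, $\Theta_j\to0$ pointwise and boundedly. By the second and Lemma \ref{lem_lap}, $\|\Theta_j(\cdot,\eta)\|_{L^2(K)}\les\langle\eta\rangle^{-2}$ uniformly in $j$. So $\Theta_j\to0$ in $L^2(K\times\R^3)$. By Plancherel's theorem, the kernel of $W(V_0+U_j)-W(V_0)$ on $K\times K$ is $k_{U_j}$ plus a term that tends to zero in $L^2(K\times K)$.

If $|x|\le1$ and $|t|\le\varrho$, then $\sigma_\Pi x\in K$. By (\ref{kernel}) and (\ref{symm}),
$$
\int_K|k_{U_j}(x,y)|\dd y\ge\int_{|t|\le\varrho,\ t<x\cdot\omega}|LU_j|\dd\Pi=\frac12\int_{|t|\le\varrho}|LU_j|\dd\Pi .
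$$
Averaging over $|x|\le1$ proves the claim for $p=\infty$. The case $p=1$ is the same, since $|k_{U_j}|$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_converse}]
We may assume $\epsilon\le\epsilon_0$. The set
$$
\mathcal U=\{V\text{ real}\mid|V|\le w,\ \|V\|_{3/2,1}\le\epsilon\}
$$
is complete in the $L^{3/2,1}$ metric. For $p\in\{1,\infty\}$ and $n\ge1$, the subset $\mathcal U_{p,n}=\{V\in\mathcal U\mid\|W(V)\|_{p\to p}\le n\}$ is closed, by Lemma \ref{lem_cont}(i). We show that it has empty interior. Baire's theorem then yields a $V$ with $W_-$ unbounded on $L^1$ and on $L^\infty$. Conjugation and duality give the same for $W_+$ and $W_\pm^*$.

Suppose $\mathcal U_{p,n}$ has an interior point $V_0$. Let $D_r=\{x\mid|x|\le r,\ w(x)\le r\}$. After a small perturbation, we may assume that $V_0$ vanishes outside some $D_r$ and that $\|V_0\|_{3/2,1}<\epsilon$. Then there is $0<\tau\le\epsilon-\|V_0\|_{3/2,1}$ such that $V_0+U\in\mathcal U_{p,n}$ for all real $U$ with $|U|\le w\one_{D_r^c}$ and $\|U\|_{3/2,1}\le\tau$. By Lemma \ref{lem_nonlinear},
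\begin{equation}\label{bound}
N(w')\le4n/c
\end{equation}
for every bounded, compactly supported $w'$ with $0\le w'\le w\one_{D_r^c}$ and $\|w'\|_{3/2,1}\le\tau$.

By Lemma \ref{lem_N}, $N(w)=\infty$ and $N(w\one_{D_r})<\infty$. So for $w_1=w\one_{D_{r'}\setminus D_r}$, the finite number $N_1=N(w_1)$ tends to infinity with $r'$. By Lemmas \ref{lem_F} and \ref{lem_N}, $\|w_1\|_{3/2,1}\le C_1N_1$.

We now thin out $w_1$. For $0<\vartheta<1$ let $\Sigma_j=\{x\mid jx_1\in[0,\vartheta)+\Z\}$. Then $\one_{\Sigma_j}\to\vartheta$ weakly-$*$ on $\R^3$, and also on each plane that is not perpendicular to the $x_1$-axis. By dominated convergence and Fatou's lemma, respectively,
$$
\lim_j\|w_1\one_{\Sigma_j}\|_{3/2,1}=\vartheta^{2/3}\|w_1\|_{3/2,1},\qquad
\liminf_jN(w_1\one_{\Sigma_j})\ge\vartheta^{1/2}N_1 .
$$
Choose $\vartheta$ so that $2C_1N_1\vartheta^{2/3}=\tau$. For large $j$, (\ref{bound}) applies to $w'=w_1\one_{\Sigma_j}$. But $N(w')\gtrsim\tau^{3/4}N_1^{1/4}$, which contradicts (\ref{bound}) when $r'$ is large.
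\end{proof}

\subsection{Proofs of Corollary \ref{cor_radial} and of Theorem \ref{thm_lorentz}}
\begin{proof}[Proof of Corollary \ref{cor_radial}]
We know that $B\subset\F$. For radial $w\ge0$, the constant density gives
$$
\|w\|_\F\ge N(w)\gtrsim\int_0^\infty\Big(\int_t^\infty w(r)^2r\dd r\Big)^{1/2}dt\gtrsim\sum_k2^k\Big(\int_{2^k}^{2^{k+1}}w(r)^2r\dd r\Big)^{1/2}.
$$
The last sum is comparable to the norm of $w$ in $B$. For (i) and (ii), apply Theorem \ref{thm_converse} to $\langle x\rangle^{-2}/\log(2+|x|)$ and to $(|x|-1)^{-1/2}\one_{1<|x|<2}$. Neither function is in $B$.
\end{proof}

To prove Theorem \ref{thm_lorentz}, we interpolate $X$ with a space adapted to $L^2$. For a symbol $\phi$, $\lambda>0$, and $a\in L^2(S^2)$, let $\phi_\lambda a=\int_{S^2}\phi(\cdot,\lambda\omega)a(\omega)\dd\omega$. Let $Y$ be the space of symbols for which
$$
\|\phi\|_Y=\sup|\phi|+\|\Op\phi\|_{2\to2}+\sup_{\lambda>0}\ \sup_{u\ge0,\ \|u\|_\K\le1}\lambda^{1/2}\|u^{1/2}\phi_\lambda\|_{L^2(S^2)\to L^2}<\infty .
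$$

\begin{lemma}\label{lem_Y}
We have $e\in Y$, properties {\rm(a)} and {\rm(b)} hold in $Y$, and $\|A_U\|_{\B(Y)}\les\|U\|_\K$ for $U\in L^{3/2,1}$.
\end{lemma}
\begin{proof}
By Cauchy--Schwarz, the kernel $u(x)^{1/2}|x-y|^{-1}u'(y)^{1/2}$ defines an operator on $L^2$ of norm at most $\|u\|_\K^{1/2}\|u'\|_\K^{1/2}$. The kernel of $e_\lambda e_\lambda^*$ is $4\pi\sin(\lambda|x-y|)/(\lambda|x-y|)$, so $e\in Y$.

The same bound shows that $\|u^{1/2}R_0(z)u^{1/2}\|_{2\to2}\les\|u\|_\K$ for all nonreal $z$. By Kato's theory of smooth operators \cite{kato}, used in this way in \cite{rs}, this implies
\begin{equation}\label{smooth}
\int_0^\infty\|u^{1/2}R_\lambda^*g\|_2^2\,\lambda\dd\lambda\les\|u\|_\K\|g\|_2^2\qquad(g\in C_c^\infty).
\end{equation}

Consider $\phi'=R_{|\eta|}u^{1/2}Mu^{1/2}\phi$ in two cases: $u=|U|$ with $M=U/|U|$, or $u=\one_K$ with $M\in\B(L^2(K))$ independent of $\eta$. We claim that $\|\phi'\|_Y\les\|M\|\|u\|_\K\|\phi\|_Y$, with a constant that may depend on $K$ in the second case. For the first term of the norm this is clear. For the third it follows from the kernel bound above. For the second,
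\begin{align*}
|\langle(\Op\phi')f,g\rangle|&\les\|M\|\int_0^\infty\big\|u^{1/2}\phi_\lambda\widehat f(\lambda\,\cdot)\big\|_2\,\|u^{1/2}R_\lambda^*g\|_2\,\lambda^2\dd\lambda\\
&\les\|M\|\|u\|_\K\|\phi\|_Y\|f\|_2\|g\|_2,
\end{align*}
by Cauchy--Schwarz, Plancherel's theorem, and (\ref{smooth}).

The first case is the bound for $A_U$. Multiplication by $e^{i\eta\cdot y}$ is an isometry of $Y$, which gives (a). Together with (\ref{inv}) and the second case, it gives (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_lorentz}(i)]
Let $1/3<\theta<1$. Define $Z$ by the norm
$$
\|\phi\|_Z=\inf\Big\{\sum_j\|\phi_j\|_X^{1-\theta}\|\phi_j\|_Y^\theta\ \Big|\ \phi=\sum_j\phi_j,\ \phi_j\in X\cap Y\Big\},
$$
where the series converge uniformly. This is a Banach space, and it is admissible by Lemmas \ref{lem_Xadm} and \ref{lem_Y}. By (\ref{OpX}) and the Riesz--Thorin theorem, $\|\Op\phi\|_{p\to p}\le\|\phi\|_Z$ when $|1/p-1/2|=(1-\theta)/2$. As $\theta$ varies, these exponents cover $(6/5,6)\setminus\{2\}$. In view of Proposition \ref{prop_wiener}, it suffices to prove that
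\begin{equation}\label{AZ}
\|A_U\|_{\B(Z)}\les\|U\|_{3/2,1}.
\end{equation}

By (\ref{AX}) and Lemma \ref{lem_Y}, $\|A_U\|_{\B(Z)}\les\|U\|_\F^{1-\theta}\|U\|_\K^\theta$ for $U\in\F$. Decompose $U$ according to the dyadic level sets of $|U|$. Then (\ref{AZ}) follows if every set $E$ of finite measure has a partition into sets $E_k$ with
\begin{equation}\label{partition}
\sum_k\|\one_{E_k}\|_\F^{1-\theta}\|\one_{E_k}\|_\K^\theta\les|E|^{2/3}.
\end{equation}

By scaling, let $|E|=1$. The function $h(x)=\sup_{r>0}|E\cap B(x,r)|/r$ takes values in $(0,2]$. For $k\ge0$ put $E_k=\{x\in E\mid2^{-k}<h(x)\le2^{1-k}\}$.

Each point of $E_k$ is the center of a ball of some radius $r<2^k|E\cap B(x,r)|$. By Vitali's lemma, $E_k$ is covered by open balls whose radii have sum $\les2^k$. Hence $\|\one_{E_k}\|_\F\les2^{k/2}$.

On the other hand, a ball $B(y,r)$ that contains a point $x\in E_k$ lies in $B(x,2r)$. So $|E_k\cap B(y,r)|\les\min(r^3,2^{-k}r,1)$ for all $y$ and $r$, and
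$$
\|\one_{E_k}\|_\K\les\int_0^\infty\min(r,\,2^{-k}r^{-1},\,r^{-2})\dd r\les(1+k)2^{-k}.
$$
The $k$-th term in (\ref{partition}) is thus $\les(1+k)2^{k(1-3\theta)/2}$, which is summable because $\theta>1/3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_lorentz}(ii)]
We first construct real $U_\delta$ such that, as $\delta\to0$,
\begin{equation}\label{goal}
\|U_\delta\|_{3/2,1}\to0,\qquad\|W(U_\delta)\|_{p\to p}\to\infty,\qquad\|W(U_\delta)^*\|_{p\to p}\to\infty
\end{equation}
for every $6<p<\infty$.

Let $U$ be real and bounded with compact support, and let $f\in C_c^\infty$ be real. Let $F_z(r)$ be $r$ times the mean of $f$ over the sphere $|y-z|=r$. Integrating first over the direction of $\eta$, we find
$$
W_1(U)f=-\frac2\pi\int_0^\infty R_\lambda\big(U\,\lambda\operatorname{Im}R_\lambda f\big)\dd\lambda,\qquad
\lambda\operatorname{Im}R_\lambda f(z)=\int_0^\infty\cos(\lambda r)F_z'(r)\dd r .
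$$
Inversion of the cosine transform then gives
\begin{equation}\label{real}
\operatorname{Re}W_1(U)f(x)=-\int\frac{U(z)\,F_z'(|x-z|)}{4\pi|x-z|}\dd z .
\end{equation}

Let $\varphi(y)=(|y|^2-1)/(2y_3)$. Its level sets are the spheres through the unit circle $\mathcal C$ of the plane $y_3=0$. More precisely, with $e_3=(0,0,1)$,
$$
\varphi(y)-s=\frac{|y-se_3|^2-1-s^2}{2y_3},\qquad\nabla\varphi(y)=\frac{y-\varphi(y)e_3}{y_3}.
$$
Fix $b\in C_c^\infty(\{y_3>0\})$ with $0\le b\le1$ and $b=1$ on $\{y_3\ge1/2,\ |y|\le3\}$. Put $f=b\cos(\varphi/\delta)$. For a small fixed $\kappa>0$, let $\mathcal T$ be the $\kappa\delta$-neighborhood of $\mathcal C$, and let
$$
\Sigma=\{z\mid|(z_1,z_2)|<\kappa\delta,\ 0<z_3<1,\ \sin(z_3/\delta)>1/2\}.
$$
Both sets have measure comparable to $\delta^2$, and $f=0$ on $\mathcal T$ for small $\delta$. Set
$$
U_\delta=a\one_\Sigma,\qquad a=\delta^{-4/3}/\log(1/\delta).
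$$
Then $\|U_\delta\|_{3/2,1}\to0$ and $\|U_\delta\|_\K\les a\delta^2\log(1/\delta)=\delta^{2/3}$.

For $z\in\Sigma$ and $x\in\mathcal T$, we have $r=|x-z|=(1+z_3^2)^{1/2}+O(\kappa\delta)$. On the part of the sphere $|y-z|=r$ in the support of $b$, it follows that $\varphi=z_3+O(\kappa\delta)$. So $\sin(\varphi/\delta)\ge1/4$ there, if $\kappa$ is small. The normal derivative of $\varphi$ there is $r/y_3+O(\delta)\gtrsim1$. Moreover $b=1$ on a fixed fraction of the sphere. Hence $-F_z'(r)\gtrsim1/\delta$ for small $\delta$. By (\ref{real}),
$$
\operatorname{Re}W_1(U_\delta)f\gtrsim a\delta\quad\text{on }\mathcal T .
$$

By Lemma \ref{lem_Y} and the Born series for (\ref{LS}),
$$
\|W(U_\delta)-I-W_1(U_\delta)\|_{2\to2}\les\|U_\delta\|_\K^2\les\delta^{4/3}.
$$
This remainder, or its adjoint, applied to $f$ has mean absolute value $O(\delta^{1/3})=o(a\delta)$ on $\mathcal T$. Recall that $W_1(U_\delta)^*=-W_1(U_\delta)$. Therefore both $\|W(U_\delta)f\|_p$ and $\|W(U_\delta)^*f\|_p$ are at least a constant times
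$$
a\delta\,|\mathcal T|^{1/p}\approx\delta^{2/p-1/3}/\log(1/\delta).
$$
Since $\|f\|_p\les1$, this proves (\ref{goal}).

Now let $\epsilon\le\epsilon_0$, and work in the complete metric space of real $V$ with $\|V\|_{3/2,1}\le\epsilon$. Let $p$ be one of the exponents $6+1/k$, $k\ge1$, or its conjugate. The set $\{V\mid\|W(V)\|_{p\to p}\le n\}$ is closed, by Lemma \ref{lem_cont}(i).

If this set had an interior point, it would have one, $V_0$, of norm less than $\epsilon$. It would then contain $V_0+U_\delta(\cdot-y)$ for all $y$ and all small $\delta$. By translation invariance, $\|W(U_\delta+V_0(\cdot+y))\|_{p\to p}\le n$. Letting $|y|\to\infty$ in Lemma \ref{lem_cont}(iii) gives $\|W(U_\delta)\|_{p\to p}\le n$, contrary to (\ref{goal}).

By Baire's theorem, there is a $V$ for which $W(V)$ is unbounded for all these exponents. Since $W(V)$ is bounded on $L^2$, interpolation shows that it is unbounded for every $p\notin[6/5,6]$. Conjugation and duality give the same for $W_+$ and $W_\pm^*$.
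\end{proof}

\end{document}
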